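\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\un}{\mathrm{unit}}

\title{Zeros of Rational Forms over All but Finitely Many $p$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each degree $d$ there is a finite set of $p$-adic fields outside which every rational form of degree $d$ in more than $d^2$ variables has a non-trivial zero. The same holds for systems of forms, and for coefficients in any subfield of bounded ramification. The residue field is arbitrary and may be $\F_2$.
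\end{abstract}

\maketitle

\section{Introduction}

By a $p$-adic field we mean a finite extension of $\Q_p$ for some prime $p$. Artin conjectured that a form of degree $d$ in $n>d^2$ variables over such a field always has a non-trivial zero. Terjanian \cite{Terjanian} disproved this with a quartic form over $\Q_2$ whose coefficients are rational integers. By work of Arkhipov and Karatsuba \cite{AK} and Alemu \cite{Alemu}, there is no $p$-adic field over which a fixed power of $d$ suffices for all $d$. It is therefore natural to fix the degree and to ask how many fields are exceptional.

The transfer principle of Ax and Kochen \cite{AxKochen} shows that the exceptional fields lie over finitely many primes. Each of these primes still has infinitely many fields above it, and the principle does not apply to them. In some special cases one can use a large residue field instead of a large prime. For $d=5,7,11$ this goes back to Birch and Lewis \cite{BL} and Laxton and Lewis \cite{LL}. Dumke \cite{Dumke} has shown that for $d=5$ more than $9$ residue classes are enough, and Heath-Brown \cite{HB} has treated systems of quadratic forms. These arguments count points on the reduction, so they leave out the infinitely many fields with a given small residue field. In the direction of high ramification, Kartas \cite{Kartas} has proved Artin's statement in degree $d$ for those untilts of $\F_p(\!(t^{1/p^\infty})\!)$ which contain a certain $p$-adic field depending on $d$. These fields have infinite degree over $\Q_p$.

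We show that, for forms with rational coefficients, the exceptional \emph{fields} are finite in number. In fact much more general coefficients are allowed.

\begin{theorem}\label{main}
Let $d_1,\dots,d_r$ and $e$ be positive integers. There is a finite set $S$ of isomorphism classes of $p$-adic fields, where $p$ ranges over all primes, with the following property. Let $K$ be a $p$-adic field outside $S$, and let $F_1,\dots,F_r$ be forms of degrees $d_1,\dots,d_r$ in
\[
n>d_1^2+\dots+d_r^2
\]
variables, whose coefficients lie in a subfield of $K$ of ramification index at most $e$ over $\Q_p$. Then $F_1,\dots,F_r$ have a common non-trivial zero in $K^n$.
\end{theorem}

The set $S$ does not depend on the forms. The bound $d^2$ for a single form is sharp. Indeed, the reduced norm of a central division algebra of dimension $d^2$ over $\Q_p$ has no non-trivial zero in any extension of degree prime to $d$.

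By Theorem \ref{main}, a form of degree $d$ in more than $d^2$ variables over a $p$-adic field $E$ has a zero in \emph{every} finite extension of $E$ whose degree exceeds a bound depending only on $d$ and the ramification index of $E$. In particular the hypersurface has a zero-cycle of degree one, as predicted by Kato and Kuzumaki \cite{KK}. The uniformity also removes the local conditions from Birch's theorem over almost all cyclotomic fields.

\begin{corollary}\label{cyclotomic}
For each $d\geq 2$ there is an $m_0(d)$ such that every non-singular form of degree $d$ over $\Q$ in more than $(d-1)2^d$ variables has a non-trivial zero over $\Q(\zeta_m)$ for all $m\geq m_0(d)$.
\end{corollary}

The proof of Theorem \ref{main} uses neither minimisation nor a transfer to power series in small characteristic. Following Greenberg \cite{Greenberg61}, we view the solutions modulo a power of $p$ that are not too divisible by $p$ as the points of a variety $U$ over the residue field. We then consider solutions that are polynomials in an auxiliary variable, as in the work of Tsen and Lang \cite{Lang}. The inequality $n>\sum d_j^2$ makes the variety of such polynomials highly connected. Evaluation at a point carries just enough of this connectivity back to $U$ to give a congruence of Chevalley--Warning type. Here we use Deligne's integrality theorem in the way introduced by Esnault \cite{Esnault}. The evaluation argument is inspired by the contractibility of spaces of rational maps \cite{Gaitsgory}.

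The congruence need not give a rational point of $U$, and in view of Terjanian's example it cannot. It gives a rational place instead, and a theorem of Kuhlmann then produces zeros over fields with a large residue field. An ultraproduct argument leads back to $p$-adic fields and supplies the uniformity.

\section{Preliminaries}

All schemes over a field are separated and of finite type. Fix a prime $\ell\neq p$ and an extension of the $p$-adic valuation of $\Q$ to $\Ql$. For a scheme $Y$ over $\F_q$ we put $H^i(Y)=H^i(Y\otimes\overline{\F}_q,\Ql)$. This is ordinary cohomology, not cohomology with compact support. We write $H^i_Z(Y)$ for cohomology with support in a closed subset $Z$.

The geometric Frobenius acts on these spaces. For such a space $H$, let $H^{\un}$ be the sum of the generalised eigenspaces whose eigenvalues have valuation zero. The functor $H\mapsto H^{\un}$ is exact.

\begin{lemma}[Deligne {\cite{SGA7}}, see {\cite[Theorems 1.2 and 1.3]{BER}}]\label{integral}
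Let $Y$ be a scheme over $\F_q$. The eigenvalues of Frobenius on $H^i(Y)$ are algebraic integers. If $Y$ is smooth and $Z\subseteq Y$ is closed and nowhere dense, then the eigenvalues on $H^i_Z(Y)$ are divisible by $q$.
\end{lemma}

The next lemma is a standard consequence of Artin's vanishing theorem. It involves only the number of equations, and not their degrees. This matters because Witt polynomials have very high degree.

\begin{lemma}\label{lefschetz}
Let $C\subseteq\A^N$ be the zero set of $\rho$ polynomials over $\F_q$, and let $B\subseteq C$ be closed of dimension at most $N-c$. Then $H^i_B(C)=0$ for $i<c-\rho$.
\end{lemma}

\begin{proof}
Restriction to the zero set of one function has perverse amplitude $[-1,0]$ by \cite[Corollaire 4.1.10]{BBD}. Hence the complex $\Ql[N-\rho]$ on $C$ lies in perverse degrees $\geq 0$. So does its image under $\iota^!$, where $\iota\colon B\to C$ is the inclusion. Such a complex on $B$ has no cohomology in degrees below $-\dim B$, by \cite[4.2.4]{BBD}. Thus $H^i_B(C)=0$ whenever $i-(N-\rho)<-(N-c)$.
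\end{proof}

A field $k$ is called \emph{large} if every smooth curve over $k$ with a rational point has infinitely many. A field with a non-trivial henselian valuation is large \cite[Proposition 16]{Kuhlmann04}. So is an infinite ultraproduct of finite fields, since it is pseudo-algebraically closed \cite{Ax}. We say that an extension $L/k_0$ has a \emph{rational place} if some valuation ring of $L$ contains $k_0$ and has residue field $k_0$. The case $L=k_0$ is allowed.

\begin{lemma}[Kuhlmann]\label{place}
Let $Y$ be a scheme over $k_0$ which has a point in an extension $L/k_0$ with a rational place. Then $Y(k)\neq\emptyset$ for every perfect large field $k\supseteq k_0$.
\end{lemma}

\begin{proof}
For $k=k_0$ this is \cite[Theorem 17]{Kuhlmann04}, and we reduce to that case. Let $\cO\subseteq L$ be the valuation ring, and let $\varphi\colon\cO\otimes_{k_0}k\to k$ be induced by the residue map. Write a non-zero element of $\cO\otimes k$ as $\sum a_i\otimes c_i$, with the $c_i$ linearly independent over $k_0$. Taking out a coefficient $a$ of least valuation puts it in the shape $au$ with $\varphi(u)\neq 0$. As $\cO\otimes k$ is free over $\cO$, it follows that it is a domain, and that its localisation at $\ker\varphi$ is a valuation ring with residue field $k$. Its field of fractions is therefore an extension of $k$ with a rational place, and it contains $L$.
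\end{proof}

The remaining three lemmas allow us to pass between a valued field and its residue rings.

\begin{lemma}[Greenberg \cite{Greenberg66}]\label{greenberg}
A finite system of polynomials over a complete discrete valuation ring has a zero, provided it has one modulo every power of the maximal ideal.
\end{lemma}

\begin{lemma}[N\'eron, see {\cite[\S 4]{Artin}}]\label{neron}
Let $\cO\subseteq\cO'$ be discrete valuation rings of characteristic $0$ with a common uniformiser, and suppose that the residue field of $\cO$ is perfect. Then $\cO'$ is a filtered colimit of smooth $\cO$-algebras.
\end{lemma}

\begin{lemma}[Ax--Kochen--Ershov principle]\label{AKE}
Let $E\subseteq A$ and $E\subseteq K$ be extensions of henselian valued fields whose residue fields $E^\circ$, $A^\circ$, $K^\circ$ have characteristic $0$. Suppose that $A$ has the same value group as $E$, and that every scheme over $E^\circ$ with an $A^\circ$-point has a $K^\circ$-point. Then every scheme over $E$ with an $A$-point has a $K$-point.
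\end{lemma}

\begin{proof}
Let $K'$ be an $|A|^+$-saturated elementary extension of $K$. By hypothesis $A^\circ$ embeds over $E^\circ$ in the residue field of $K'$. The relative embedding property \cite[Theorem 7.1]{Kuhlmann16}, see also \cite[\S 1.1]{GK}, gives an embedding of $A$ in $K'$ over $E$. The scheme thus has a point in $K'$, and hence in $K$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first find zeros after the residue field has been replaced by a perfect large field, and then return to $p$-adic fields. For the first step we need two facts about the cohomology of schemes that may be neither smooth nor proper.

\begin{lemma}\label{line}
Let $Y$ be a scheme over $\F_q$, and let $\Omega\subseteq Y\times\A^1$ be an open subset which maps onto $Y$. Then $H^i(Y)^{\un}\to H^i(\Omega)^{\un}$ is bijective for every $i$.
\end{lemma}

\begin{proof}
Suppose first that $Y$ is smooth. The set $\Omega$ is dense in every fibre of $Y\times\A^1\to Y$, so its complement $Z$ is nowhere dense. Lemma \ref{integral} gives $H^i_Z(Y\times\A^1)^{\un}=0$ for all $i$. Hence
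\[
H^i(Y)^{\un}\cong H^i(Y\times\A^1)^{\un}\cong H^i(\Omega)^{\un}.
\]

In general, de Jong's theorem \cite{deJong} provides a proper hypercovering $Y_\bullet\to Y$ by smooth schemes over $\F_q$. Then $\Omega_\bullet=\Omega\times_YY_\bullet$ is a proper hypercovering of $\Omega$. By cohomological descent \cite[\S\S 5--6]{Hodge3} we obtain a Frobenius equivariant map between the spectral sequences
\[
H^t(Y_s)\Longrightarrow H^{s+t}(Y)\qquad\text{and}\qquad H^t(\Omega_s)\Longrightarrow H^{s+t}(\Omega).
\]
Each $\Omega_s$ is open in $Y_s\times\A^1$ and maps onto $Y_s$. The map is therefore bijective on the unit parts of the initial terms, and so on the unit parts of the limits.
\end{proof}

For a bounded constructible $\ell$-adic complex $\mathcal K$ on $Y$, let $\tau(Y,\mathcal K)$ be the alternating sum of the traces of Frobenius on the spaces $H^i(Y\otimes\overline{\F}_q,\mathcal K)$.

\begin{lemma}\label{trace}
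Let $U$ be a scheme over $\F_q$ with $\tau(U,\Ql)\neq 0$. Then $U$ has a point in an extension of $\F_q$ with a rational place.
\end{lemma}

\begin{proof}
Assume that there is no such point. We show by noetherian induction that $\tau(Z,\mathcal K)=0$ for every reduced closed $Z\subseteq U$ and every $\mathcal K$ on $Z$. Let $Z$ be non-empty, and let $Z'\subseteq Z$ be an integral open subscheme, with function field $L$.

Suppose that every proper model of $L$ over $\F_q$ had an $\F_q$-point. The sets of such points would form a cofiltered system of non-empty finite sets, so we could choose a compatible family of them. Every element of $L$ defines a morphism to $\mathbb P^1$ on some model. The union of the local rings at the chosen points would therefore be a valuation ring of $L$ with residue field $\F_q$, contrary to our assumption.

After shrinking $Z'$ we thus have an open immersion $j\colon Z'\to P$, with $P$ proper and $P(\F_q)=\emptyset$. By the finiteness theorem and the trace formula \cite{SGA45},
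\[
\tau(Z',\mathcal K)=\tau(P,Rj_*\mathcal K)=0.
\]
Let $\iota$ be the inclusion of $Z\setminus Z'$ in $Z$. The localisation sequence gives
\[
\tau(Z,\mathcal K)=\tau(Z',\mathcal K)+\tau(Z\setminus Z',\iota^!\mathcal K),
\]
and the last term vanishes by induction.
\end{proof}

We come to the main step. Let $W$ denote the ring of Witt vectors. If $E$ is a $p$-adic field with residue field $\F_q$ and $k\supseteq\F_q$ is perfect, we put
\[
E_k=E\otimes_{W(\F_q)}W(k).
\]
This is a complete discretely valued field with residue field $k$, and a uniformiser of $E$ is a uniformiser of $E_k$.

\begin{lemma}\label{key}
Let $F_1,\dots,F_r$ be forms of degrees $d_1,\dots,d_r$ over $E$ in $n>\sum d_j^2$ variables, and let $k\supseteq\F_q$ be perfect and large. Then the forms have a common non-trivial zero over $E_k$.
\end{lemma}

\begin{proof}
Expand the variables and the forms in a basis of $E$ over $W(\F_q)[1/p]$. This multiplies $n$ and $\sum d_j^2$ by the same factor. After clearing denominators we may therefore assume that the coefficients lie in $W(\F_q)$, and look for a zero over $W(k)$.

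Fix $M\geq 1$. Since $n>\sum d_j^2$, we can choose $a\geq 1$ so large that the numbers $m_j=d_ja+M$ satisfy
\begin{equation}\label{slack}
na>\sum_{j=1}^r d_jm_j .
\end{equation}
Put $m=\max m_j$. Witt vectors of length $m$ form a ring scheme $W_m$ over $\F_q$, with underlying scheme $\A^m$. For $b\leq m$ we write $x\equiv 0\pmod{V^b}$ if the first $b$ coordinates of $x$ vanish. This condition defines an ideal. Over a perfect field it means that $p^b$ divides $x$. Let $U\subseteq W_m^n$ be the locally closed subscheme given by
\[
F_j(\x)\equiv 0\pmod{V^{m_j}}\quad(1\leq j\leq r),\qquad \x\not\equiv 0\pmod{V^a}.
\]
We claim that
\begin{equation}\label{acyclic}
H^0(U)^{\un}=\Ql\qquad\text{and}\qquad H^i(U)^{\un}=0\quad\text{for }i>0,
\end{equation}
where Frobenius acts trivially on the first space.

Let $D$ be a positive integer. The polynomials
\[
\x(T)=\x_0+\x_1T+\dots+\x_DT^D,\qquad \x_h\in W_m^n,
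\]
form an affine space of dimension $N=nm(D+1)$. Let $C$ be the closed subscheme on which, for each $j$, all coefficients of $F_j(\x(T))$ vanish modulo $V^{m_j}$. It is defined by
\[
\rho=\sum_{j=1}^r m_j(d_jD+1)
\]
equations. Let $B\subseteq C$ be the closed subset on which all $\x_h$ vanish modulo $V^a$. Then $\dim B\leq N-c$, where $c=na(D+1)$. By \eqref{slack}, the difference $c-\rho$ tends to infinity with $D$.

Write $[\lambda]=(\lambda,0,\dots,0)\in W_m$. As the $F_j$ are homogeneous, the rule $(\lambda,\x)\mapsto[\lambda]\x$ defines a morphism $\A^1\times C\to C$. It is the identity for $\lambda=1$ and constant for $\lambda=0$. By homotopy invariance, $C$ has the cohomology of a point. Lemma \ref{lefschetz} now shows that
\begin{equation}\label{connected}
H^i(C\setminus B)\cong H^i(\operatorname{Spec}\F_q)\qquad\text{for } i<c-\rho-1 .
\end{equation}

Consider the open set
\[
\Omega=\{(\x,w)\in(C\setminus B)\times\A^1:\ \x([w])\not\equiv 0\pmod{V^a}\}.
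\]
It maps onto $C\setminus B$. Indeed, a point of $C\setminus B$ over an algebraically closed field has the shape $p^b\y(T)$, where $b<a$ and $\y(T)$ is non-zero modulo $p$. We may then take any $w$ at which the reduction of $\y(T)$ does not vanish. By Lemma \ref{line},
\[
H^i(\Omega)^{\un}\cong H^i(C\setminus B)^{\un}.
\]
Evaluation defines a morphism
\[
\Omega\longrightarrow U,\qquad(\x,w)\longmapsto\x([w]).
\]
It has a section, which sends a point of $U$ to the corresponding constant polynomial together with $w=0$. Hence $H^i(U)^{\un}$ injects into $H^i(\Omega)^{\un}$.

The scheme $U$ does not depend on $D$. Taking $D$ large in \eqref{connected}, we find that $H^i(U)^{\un}$ vanishes for $i>0$ and has dimension at most $1$ for $i=0$. Moreover $C\setminus B$ is then non-empty, and so are $\Omega$ and $U$. Thus $H^0(U)^{\un}$ contains the constants, and \eqref{acyclic} follows.

By \eqref{acyclic} and Lemma \ref{integral}, the number $\tau(U,\Ql)-1$ has positive valuation. In particular $\tau(U,\Ql)\neq 0$. Lemmas \ref{trace} and \ref{place} yield a point of $U(k)$. We lift it to $W(k)^n$ and write it as $p^b\y$, where $b<a$ and some coordinate of $\y$ is a unit. Since $m_j-d_jb\geq M$, we have
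\[
F_j(\y)\equiv 0\pmod{p^M}\qquad(1\leq j\leq r).
\]
The same coordinate is a unit for infinitely many $M$, and we may scale it to be $1$. Lemma \ref{greenberg} then gives a common zero with that coordinate equal to $1$.
\end{proof}

Suppose now that Theorem \ref{main} fails. Then there are pairwise non-isomorphic $p$-adic fields $K_1,K_2,\dots$, subfields $E_\nu\subseteq K_\nu$ of ramification index at most $e$, and systems $\mathbf F_\nu$ over $E_\nu$ of the given degrees which have no non-trivial zero over $K_\nu$. By setting variables equal to zero we may assume that $n=1+\sum d_j^2$.

Lang \cite{Lang} showed that such systems have zeros over every field $\F_q(\!(t)\!)$. By \cite{AxKochen} they therefore have zeros over every $p$-adic field of sufficiently large residue characteristic. After passing to a subsequence we may thus assume that all $K_\nu$ lie over the same prime $p$. Since $\Q_p$ has only finitely many extensions of each degree,
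\begin{equation}\label{degree}
[K_\nu:\Q_p]\longrightarrow\infty .
\end{equation}

Let $\F_{q_\nu}$ be the residue field of $E_\nu$, and let $k_\nu$ be the perfect closure of $\F_{q_\nu}(\!(s)\!)$. The $s$-adic valuation of $k_\nu$ is henselian, with residue field $\F_{q_\nu}$. In particular $k_\nu$ is large. By Lemma \ref{key}, the system $\mathbf F_\nu$ has a non-trivial zero over $A_\nu=(E_\nu)_{k_\nu}$.

Fix a non-principal ultrafilter. Let $E$, $A$, $K$, $k_E$, $k_A$ be the ultraproducts of the fields $E_\nu$, $A_\nu$, $K_\nu$, $\F_{q_\nu}$, $k_\nu$. The $\mathbf F_\nu$ define a system $\mathbf F$ over $E$. By \L o\'s's theorem it has a non-trivial zero over $A$ but none over $K$. We shall contradict this by means of Lemma \ref{AKE}.

For $L\in\{E,A,K\}$ let $\cO_L$ be the ultraproduct of the rings of integers, and put
\[
\mathfrak p_L=\bigcap_{i\geq 1}p^i\cO_L,\qquad \cO_L^\circ=\cO_L/\mathfrak p_L .
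\]
The ring $\cO_L$ is a henselian valuation ring, and so are its quotients and localisations at prime ideals. The ideal $\mathfrak p_L$ is prime. We give $L$ the valuation ring $(\cO_L)_{\mathfrak p_L}=\cO_L[1/p]$. Its residue field $L^\circ=\cO_L^\circ[1/p]$ has characteristic $0$. Since $E_\nu$ and $A_\nu$ have the same value group, so do $E$ and $A$. It remains to check the last hypothesis of Lemma \ref{AKE}.

\begin{lemma}\label{core}
Every scheme $Y$ over $E^\circ$ with an $A^\circ$-point has a $K^\circ$-point.
\end{lemma}

\begin{proof}
Let $\pi\in\cO_E$ be given by uniformisers of the $E_\nu$. It generates the maximal ideals of both $\cO_E$ and $\cO_A$. By the bound on the ramification, $p$ divides $\pi^e$. Hence $\cO_E^\circ\subseteq\cO_A^\circ$ are discrete valuation rings with the common uniformiser $\pi$. Their residue fields are $k_E$ and $k_A$, and $k_E$ is perfect.

By Lemma \ref{neron} there is a smooth $\cO_E^\circ$-algebra $R$, with a homomorphism to $\cO_A^\circ$, such that $Y$ has a point in $R[1/p]$. The scheme $X=\operatorname{Spec}R/\pi R$ over $k_E$ then has a point in $k_A$. The $s$-adic valuations define a rational place of $k_A/k_E$. By Lemma \ref{place},
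\begin{equation}\label{points}
X\text{ has a point in every perfect large field containing }k_E .
\end{equation}

Let $\mathfrak q$ be the radical of $p\cO_K^\circ$, which is a prime ideal containing $\pi$. Let $\cO'$ be the localisation of $\cO_K^\circ$ at $\mathfrak q$, and let $k\supseteq k_E$ be its residue field. We claim that $X(k)\neq\emptyset$.

If $k_E$ is infinite, then it is perfect and large, and \eqref{points} gives a point already in $k_E$. Suppose that $k_E=\F_q$ is finite. There are two cases.

If the ramification indices of the $K_\nu$ are bounded on a set of the ultrafilter, then $\mathfrak q$ is the maximal ideal. So $k$ is the ultraproduct of the residue fields of the $K_\nu$. It is infinite by \eqref{degree}, hence perfect and large, and \eqref{points} applies.

Otherwise, the element given by uniformisers of the $K_\nu$ is a non-unit, no power of which is divisible by $p$. Thus $\mathfrak q$ is not maximal, and $\cO_K^\circ/\mathfrak q$ is a non-trivial henselian valuation ring of $k$. The perfect closure of $k$ is then henselian as well, and therefore large. By \eqref{points} the affine scheme $X$ has a point in this perfect closure. As $X$ is defined over $\F_q$, we may raise the coordinates to the power $q^i$. For large $i$ this gives a point in $k$, which proves the claim.

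Since $R$ is smooth and $\cO'$ is henselian, the point lifts to a homomorphism $R\to\cO'$ over $\cO_E^\circ$. On inverting $p$ we obtain a point of $Y$ in $K^\circ$.
\end{proof}

We apply Lemma \ref{AKE} to the projective scheme defined by $\mathbf F$, and find that $\mathbf F$ has a non-trivial zero over $K$. This contradiction proves Theorem \ref{main}.\qed

\begin{proof}[Proof of Corollary \ref{cyclotomic}]
Let $S$ be the set given by Theorem \ref{main} for a single form of degree $d$ and $e=1$. Each field in $S$ contains only finitely many roots of unity. For large $m$, therefore, no completion of $\Q(\zeta_m)$ lies in $S$, and every archimedean completion is complex. Since $(d-1)2^d\geq d^2$, the form has a non-trivial zero in every completion. By Skinner's extension \cite{Skinner} of Birch's theorem, see also \cite{FM}, a non-singular form in more than $(d-1)2^d$ variables over a number field satisfies the Hasse principle.
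\end{proof}

The argument has two limitations. It gives no explicit description of $S$, so it does not lower the bound of \cite{Dumke} for quintic forms. Nor does it settle whether Artin's conjecture in degree $d$ holds for \emph{all} forms over all but finitely many $p$-adic fields, because the coefficients must have bounded ramification. That hypothesis was used only in Lemma \ref{core}, where N\'eron's theorem requires a discrete valuation.

\end{document}
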